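\documentclass[a4paper,11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\tri{\mathcal{T}}
\def\lst{\mathbf{T}}
\def\Te{\Delta_{\emptyset}}
\def\Tt{\Delta_{\mathfrak{t}}}
\def\Tq{\Delta_{\mathfrak{q}}}
\def\nt{n_{\mathfrak{t}}}
\def\nq{n_{\mathfrak{q}}}
\DeclareMathOperator{\cf}{cf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{$\Z_2$--Thurston Norm and Complexity of\\ Closed Hyperbolic 3--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exact complexity of infinitely many closed hyperbolic 3--manifolds. They are Dehn fillings of the minimally twisted five-chain link, and their complexity is five more than the sum of the partial quotients of the filling slopes. The proof combines a structure theorem for minimal triangulations that nearly attain the $\Z_2$--Thurston norm bound with a new, sharp bound coming from a cohomology group of rank four.
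\end{abstract}

\noindent\textbf{AMS Classification} 57Q15, 57K32; 57K31\\
\textbf{Keywords} hyperbolic 3--manifold, minimal triangulation, layered triangulation, complexity, Dehn filling, chain link

\section{Introduction}

The complexity $c(M)$ of a closed 3--manifold $M$ is the least number of tetrahedra from which $M$ can be obtained by pairing faces. For hyperbolic manifolds it coincides with the invariant of Matveev~\cite{Mat}. Jaco, Rubinstein and Tillmann computed it for infinite families of spherical manifolds \cite{JRT09,JRT11,JRT13} and, with Spreer, for infinite families with geometry $\widetilde{\mathrm{SL}_2(\R)}$ \cite{JRST}. Hobkirk and Spreer~\cite{HS} have recently added the lens spaces $L(3n,1)$.

For closed hyperbolic manifolds, exact values have been available only in the finite range covered by the censuses. For infinite families there are bounds up to a multiplicative constant \cite{MPV,NW,LP}, and upper bounds that agree with the census \cite{MP,Fom}. The closest earlier result is due to Jaco, Rubinstein, Spreer and Tillmann~\cite{JRSTfill}. They determine the complexity of infinite families of Dehn fillings up to an additive constant, and point out that no infinite family of closed hyperbolic manifolds has known complexity. This paper provides such families.

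The lower bounds in \cite{JRT09,JRT13,JRST,JRSTfill} use the \emph{$\Z_2$--Thurston norm}. If $M$ is closed, orientable, irreducible and not $\R P^3$, then the norm $\|\varphi\|$ of $\varphi\in H^1(M;\Z_2)$ is the least value of $-\chi(S)$, where $S$ is an embedded, possibly one-sided surface that is dual to $\varphi$ and has no sphere components. By \cite[Theorem 1]{JRST} (see also Nakamura~\cite{Nak}), every $\varphi\neq0$ satisfies
\begin{equation}\label{eq:JRST}
c(M)\ge 1+2\|\varphi\|.
\end{equation}

\subsection{Closed hyperbolic manifolds}

Label the vertices of a 4--simplex $1,\dots,5$, and remove open neighbourhoods of the vertices from its boundary 3--sphere. Let $N$ be the double cover of the result, branched along the ten edges. The interior of $N$ is a hyperbolic manifold made of ten regular ideal tetrahedra. It is the complement of the minimally twisted chain link with five components \cite{DT,MPR}.

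The boundary torus $T_i$ of $N$ double covers the link of vertex $i$. This link is the boundary of a tetrahedron on the other four labels $j,k,l,m$. Its opposite edges $jk$ and $lm$ lift to parallel curves on $T_i$, whose slope we write as $(jk|lm)$. We identify the slopes on $T_i$ with $\Q\cup\{\infty\}$ by the following choice of framing.
\begin{equation}\label{eq:framing}
\begin{array}{c|ccccc}
 & T_1&T_2&T_3&T_4&T_5\\ \hline
-1 & (24|35)&(13|45)&(15|24)&(13|25)&(12|34)\\
0 & (23|45)&(14|35)&(14|25)&(15|23)&(14|23)\\
\infty & (25|34)&(15|34)&(12|45)&(12|35)&(13|24)
\end{array}
\end{equation}
For a positive rational number with continued fraction $\alpha=[c_0,\dots,c_n]$, let $\cf(\alpha)=c_0+\dots+c_n$.

\begin{theorem}\label{thm:main}
For every $B$ there is an $R$ with the following property. Let $M=N(\alpha_1,\dots,\alpha_5)$, where each filling slope has the form
$$\alpha_i=[2,\ a_1,\dots,a_s,\ 2b_1,\dots,2b_r,\ 1],\qquad s\ge0,\quad a_1+\dots+a_s\le B,\quad r\ge R.$$
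Here $r$, $s$ and the positive integers $a_j,b_j$ may depend on $i$. Suppose that some class in $H^1(M;\Z_2)$ is non-zero on the cores of all five filling solid tori. Then $M$ is hyperbolic and
$$c(M)=5+\sum_{i=1}^5\cf(\alpha_i).$$
\end{theorem}

The cohomological hypothesis is a parity condition. Writing $\alpha_i=p_i/q_i$, it holds for instance if $p_iq_i$ is odd for $i=1,2,5$ and $p_i$ is even for $i=3,4$.

\begin{corollary}\label{cor:family}
Let $\lambda_k=[2,\dots,2,1]$ and $\mu_k=[2,1,1,2,\dots,2,1]$, where in both cases the entries add up to $2k+1$. For all sufficiently large $k$, the manifold $N(\lambda_k,\lambda_k,\mu_k,\mu_k,\lambda_k)$ is hyperbolic and has complexity $10k+10$.
\end{corollary}

For every large $n$, Theorem~\ref{thm:main} certifies exponentially many hyperbolic manifolds of complexity exactly $n$ (see \S\ref{subsec:families}). Their minimal triangulations are explicit. The constant $R$ comes from a compactness argument, and we do not compute it. The lower bound rests on the following two results.

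\subsection{Rank one}

Say that a triangulation of a Dehn filling \emph{displays the filling} if it has solid torus subcomplexes $W_i$ with disjoint interiors, each bounded by two faces, whose cores form the core link of the filling. Our first ingredient says that if (\ref{eq:JRST}) is nearly attained, then the solid tori of a long filling can be found in a minimal triangulation.

\begin{theorem}\label{thm:rank one}
Let $Q$ be a compact orientable 3--manifold whose interior is hyperbolic of finite volume, and fix a base slope on each boundary torus. For all $D$ and $L$ there is an $R$ with the following property. Let $M$ be a closed Dehn filling of $Q$ along slopes at distance at least $R$ from the base slopes in the Farey graph, and suppose that
$$c(M)\le D+2\|\varphi\|$$
for some $0\ne\varphi\in H^1(M;\Z_2)$. Then some minimal triangulation of $M$ displays the filling. Moreover, each $W_i$ can be taken to arise from a smaller solid torus subcomplex by layering at least $L$ tetrahedra.
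\end{theorem}

\subsection{Rank four}

Once the solid tori have been found they can be removed, and more cohomology becomes available. We use a subgroup of rank four of $H^1(N;\Z_2)$. Let $\theta_i$ be the one-vertex triangulation of $T_i$ with slopes $-1,0,\infty$, and let $d$ denote the flip distance between one-vertex triangulations of a torus.

\begin{theorem}\label{thm:rank four}
Suppose that a minimal triangulation of a closed hyperbolic filling of $N$ displays the filling. Let $\theta_i'$ be the triangulation of $\partial W_i$, and let $m$ be the number of tetrahedra outside $W_1,\dots,W_5$. Then $m\ge 3+\sum d(\theta_i,\theta'_i)$. If all slopes of all $\theta_i'$ lie in $[2,3]$, then
$$m\ge 10+\sum_{i=1}^5 d(\theta_i,\theta'_i).$$
\end{theorem}

Theorem~\ref{thm:rank one} is proved in \S\ref{sec:rank one}, Theorem~\ref{thm:rank four} in \S\ref{sec:rank four}, and Theorem~\ref{thm:main} in \S\ref{sec:examples}.

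\section{Preliminaries}

The first two subsections collect known results. The others extend the colourings, edge flips and degree counts of \cite{JRT09,JRT13,JRST} to cohomology groups of any rank. All 3--manifolds are orientable, and incompressible means geometrically incompressible.

\subsection{Slopes and one-sided surfaces}

Write $\iota(s,s')$ for the intersection number of two slopes on a torus. The \emph{Farey graph} joins $s$ to $s'$ when $\iota(s,s')=1$. Its triangles are the one-vertex triangulations of the torus. They are the vertices of the \emph{Farey tree}, whose edges are the flips.

The \emph{parity} of a slope is its class modulo two. For each of the three parities $v$, the slopes of parity $v$ form a tree, in which $s$ and $s'$ are adjacent when $\iota(s,s')=2$. We write $d$ for the distance in this \emph{parity tree} as well. A triangulation $\theta$ has one slope $\theta(v)$ of parity $v$, and the map $\theta\mapsto\theta(v)$ collapses those edges of the Farey tree that flip a slope of another parity. In particular, it takes geodesics to geodesics, and
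\begin{equation}\label{eq:three trees}
d(\theta,\theta')=\sum_v d(\theta(v),\theta'(v)).
\end{equation}
This relation also underlies the treatment of punctured torus bundles in \cite{JRSTideal}. Along a geodesic from $u$ in a parity tree, the integer $\frac12\iota(u,\cdot)$ increases by a positive odd number at each step. Hence
\begin{equation}\label{eq:half}
d(u,s)\le\tfrac12\iota(u,s)\quad\text{and}\quad d(u,s)\equiv\tfrac12\iota(u,s)\pmod 2.
\end{equation}

\begin{proposition}[Bredon--Wood \cite{BW}]\label{pro:BW}
Let $\alpha\ne s$ be slopes of the same parity. In a solid torus with meridian $\alpha$, a connected surface bounded by one curve of slope $s$ has $-\chi\ge d(\alpha,s)-1$. In the lens space with meridians $\alpha$ and $s$, the least genus of a one-sided surface is $d(\alpha,s)$.
\end{proposition}

\subsection{Layered solid tori and edges of low degree}

We use the terminology of \cite{JRlayer,JRST}. Layering a tetrahedron on an edge of a triangulated surface flips that edge. Folding a two-triangle boundary torus along an edge performs Dehn filling along the slope obtained by flipping that edge. If $\ell\ge2$ flips are needed to make $\alpha$ a slope of $\theta$, then there is a layered solid torus with boundary $\theta$, meridian $\alpha$ and $\ell-1$ tetrahedra. The edge that is flipped first has degree one in it.

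Write $\lst(p,q,p+q)$ for the layered solid torus whose boundary edges wind $p$, $q$ and $p+q$ times around the core. The complex $\lst(1,2,3)$ is one tetrahedron with two faces identified. Layering on its edge $2$ gives $\lst(1,3,4)$, whose interior edge has degree three and whose boundary edges $1,3,4$ have degrees $5,3,1$. A layered solid torus contains at most one $\lst(1,3,4)$. If it contains one, then its boundary edges have odd degree in it.

\begin{proposition}[\cite{JR,JRT09}; see {\cite[\S2]{JRST}}]\label{pro:minimal}
A minimal triangulation of a closed hyperbolic 3--manifold has the following properties.
\begin{enumerate}
\item It has one vertex, and the vertex link is the only normal sphere.
\item Every edge has degree at least three. An edge of degree three is the interior edge of a subcomplex $\lst(1,3,4)$.
\item Two distinct maximal layered solid tori meet in at most one edge.
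\item If a maximal layered solid torus with at least two tetrahedra has a boundary edge of degree four, then this edge lies in four distinct tetrahedra.
\end{enumerate}
\end{proposition}

\subsection{Colouring of edges and dual normal surfaces}\label{subsec:colouring}

For the rest of this section, $\tri$ is a minimal triangulation of a closed hyperbolic manifold $M$. Let $W_1,\dots,W_h$, where $h\ge0$, be solid torus subcomplexes that are bounded by two faces each and meet only in the vertex. Assume that the exterior $Q$ of their cores is hyperbolic. It deformation retracts to the complex $C=M\setminus\bigcup\operatorname{int}W_i$. If $C$ has $m$ tetrahedra, then it has $2m+h$ faces and, since $\chi(C)=0$, it has $m+h+1$ edges.

Let $0\neq H\le H^1(C;\Z_2)$ be a subgroup that restricts onto $H^1(\partial W_i;\Z_2)$ for each $i$. Every edge of $C$ is a loop, so it has a \emph{colour} in $V=\operatorname{Hom}(H,\Z_2)$. An edge of colour zero is \emph{null}. The \emph{rank} of a face or tetrahedron is the dimension of the span of its colours. The faces of $\partial W_i$ have rank two, so all tetrahedra incident with a null edge lie in $C$.

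The corners of a tetrahedron can be labelled by elements of $V$, uniquely up to translation, so that the colours are the differences of the labels. Call the tetrahedron \emph{skew} if the four labels have non-zero sum. There are six types:
$$\begin{array}{l|cccccc}
\text{rank}&3&2&2&1&1&0\\
\text{null edges}&0&0&1&2&3&6\\
\text{skew}&\text{yes}&\text{no}&\text{yes}&\text{no}&\text{yes}&\text{no}
\end{array}$$
As in \cite{JRST}, the last three types are called $\Tq$, $\Tt$ and $\Te$.

For $\psi\in H$, let $S_\psi$ be the normal surface in $C$ that meets each edge $e$ in $\psi(e)\in\{0,1\}$ points. We regard it as a properly embedded surface in $Q$ dual to $\psi$. If $\psi$ is non-zero on $\partial W_i$, then $S_\psi$ has one boundary curve there, parallel to the edge on which $\psi$ vanishes. No component of $S_\psi$ is a sphere, by Proposition~\ref{pro:minimal}(1). Put
$$\Lambda=\#\{\text{skew tetrahedra}\}+\sum_{e\text{ null}}(\deg e-4).$$

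\begin{lemma}[The fundamental equation]\label{lem:fundamental}
$\displaystyle\ \frac{8}{|H|}\sum_{\psi\in H}-\chi(S_\psi)=2m+2h-4-\Lambda.$
\end{lemma}

\begin{proof}
Suppose $S_\psi$ has $o$ vertices, $\nt$ triangles, $\nq$ quadrilaterals and $b$ boundary curves. Then
$$-\chi(S_\psi)=\tfrac14(3\nt+4\nq)-\tfrac14\nt+b-o.$$
We average over $H$. An edge that is not null meets half of the surfaces. So $o$ has average $\frac12(m+h+1-\#\{\text{null edges}\})$, and $3\nt+4\nq$ has average $\frac12(6m-\sum_{e\text{ null}}\deg e)$. A tetrahedron contains a triangle of $S_\psi$ exactly when $\psi$ is non-zero on the sum of its labels, so the average of $\nt$ is half the number of skew tetrahedra. The average of $b$ is $\frac34h$. Substituting these values gives the equation.
\end{proof}

\subsection{Edge flips and the surplus of an edge}\label{subsec:flips}

Call $\tri$ \emph{reduced} if no null edge of degree four lies in four distinct tetrahedra one of which has type $\Tq$. We can make $\tri$ reduced by 4--4 flips inside $C$, and these preserve minimality and $m$. Indeed, given such an edge, label its ends $0$ and the equator of the surrounding octahedron $v,v,v',v''$, where $v\ne0$. Unless $v'=v''=v$, one of the two flips replaces the edge by an edge that is not null. If $v'=v''=v$, then a flip keeps the number of null edges and replaces four tetrahedra of type $\Tq$ by four of type $\Tt$. So the process terminates. From now on $\tri$ is reduced.

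Let $e$ be a null edge of degree three, and let $\lst_e$ be the maximal layered solid torus having $e$ as an interior edge. Faces of a layered solid torus in $C$ have rank at most one, so induction on the layers shows that $\lst_e\subset C$. Its tetrahedra are either all of type $\Tq$ or all of type $\Te$. In the first case, let $u(e)$ be the null boundary edge of $\lst_e$. In the second case, let $u(e)$ be the edge $1$ of $\lst(1,3,4)\subset\lst_e$. Define the \emph{surplus} of a null edge $u$ by $\sigma(u)=0$ if $\deg u=3$, and otherwise by
$$\sigma(u)=\deg u-4-\#\{e\mid u(e)=u\}.$$

\begin{lemma}\label{lem:surplus}
We have $\sum(\deg u-4)=\sum\sigma(u)$, summing over null edges, and every surplus is non-negative. The number of tori $\lst_e$ of type $\Te$ is at most $\sum\sigma(u)$. If $\sigma(u)>0$, then $\deg u\le7\sigma(u)$. If $\sigma(u)=0$, then either $\deg u\le4$, or $\deg u=5$ and $u=u(e)$ with $\lst_e$ of type $\Tq$.
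\end{lemma}

\begin{proof}
Suppose $\lst_e$ has type $\Tq$. Then $\deg u(e)\ne3$ by Proposition~\ref{pro:minimal}(2) and (3), and $\deg u(e)\neq4$ by (4), since $\tri$ is reduced. Thus every $u(e)$ has degree at least five, which gives the first equation.

We claim that two tori $\lst_e,\lst_{e'}$ of type $\Tq$ cannot have $u(e)=u(e')=u$. Otherwise $u$ winds a positive even number of times around each of them, so a regular neighbourhood $Y$ of their union is Seifert fibred over the disc with two exceptional fibres. In $Q$, the torus $\partial Y$ bounds a solid torus, is boundary parallel or lies in a ball. But $Y$ is not a solid torus or a collar. It is not contained in a ball either, as it contains an edge that is not null. In each case $\pi_1(Y)\to\pi_1(Q)$ is therefore onto. The image of $u$ is then central, and it is a non-zero power of a non-trivial element. This is impossible in a hyperbolic manifold of finite volume.

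Now suppose $u=u(e)$ for $k$ tori of type $\Te$ and $k'\le1$ tori of type $\Tq$. If $k\ge1$, then the $k$ copies of $\lst(1,3,4)$ and the $k'$ other tori have $u$ in their boundary and share no faces. Hence $\deg u\ge5k+k'+1$ and $\sigma(u)\ge4k-3\ge k$. If $k=0$, then $\sigma(u)\ge0$ by the first paragraph. The remaining claims follow from $\deg u=\sigma(u)+4+k+k'$.
\end{proof}

\section{Rank one}\label{sec:rank one}

In this section we prove Theorem~\ref{thm:rank one}. Let $M$ be closed and hyperbolic with $c(M)\le D+2\|\varphi\|$. We apply \S\ref{subsec:colouring} with $h=0$ and $H=\{0,\varphi\}$ to a reduced minimal triangulation. Null edges are now called \emph{even}, and the others \emph{odd}. A quantity is \emph{bounded} if it has an upper bound that depends only on $D$. We may assume that $c(M)>16$.

Lemmas~\ref{lem:fundamental} and \ref{lem:surplus} give
\begin{equation}\label{eq:budget}
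\nt+\sum\sigma(u)+4\big(-\chi(S_\varphi)-\|\varphi\|\big)=2\big(c(M)-2\|\varphi\|\big)-4,
\end{equation}
where $\nt$ counts the tetrahedra of type $\Tt$. The three terms on the left are non-negative, so each is bounded.

\subsection{Bad tetrahedra}

A tetrahedron of type $\Tq$ is a \emph{loop} if its two even edges are the same edge of $M$. An even edge is \emph{good} if it has surplus zero, lies only in tetrahedra of type $\Tq$, and lies in a loop. A tetrahedron is \emph{bad} if it has an even edge that is not good.

\begin{lemma}\label{lem:bad}
The number of bad tetrahedra is bounded.
\end{lemma}

\begin{proof}
By (\ref{eq:budget}) and Lemma~\ref{lem:surplus}, the even edges that have positive surplus or lie in a tetrahedron of type $\Tt$ have bounded total degree. Any other even edge has degree at most five, and the tetrahedra around it all have type $\Tq$ or all have type $\Te$.

Suppose that $k$ edges of the first kind lie in no loop. We can choose at least $k/6$ of them so that no two lie in a common tetrahedron. Raising the weights of the chosen edges from $0$ to $2$ replaces each quadrilateral of $S_\varphi$ around them by two triangles, and increases $\chi$ by two for each chosen edge. The new normal surface is dual to $\varphi$. It has weight one on the odd edges, so it contains no vertex link and hence no sphere. Thus $k/3\le-\chi(S_\varphi)-\|\varphi\|$, and $k$ is bounded.

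It remains to bound the number of tetrahedra of type $\Te$. Every tetrahedron lies within distance four, in the dual graph, of one with an edge whose degree is not four. To see this, number its corners, and let $s_1,\dots,s_4$ be the operations of crossing a face and carrying the numbering along. Around an edge of degree four, the corresponding two operations commute. If the statement failed, then the tetrahedra reached by the sixteen words $s_1^{\epsilon_1}\cdots s_4^{\epsilon_4}$, $\epsilon_j\in\{0,1\}$, would make up all of $\tri$.

So each tetrahedron of type $\Te$ is within distance four of one of type $\Tt$, or of one of type $\Te$ with an edge whose degree is not four. There are boundedly many of these, by the first paragraph and the bound on the tori $\lst_e$ of type $\Te$ in Lemma~\ref{lem:surplus}.
\end{proof}

\subsection{The number of layered solid tori}

A \emph{cap} is a tetrahedron of type $\Tq$ with two of its faces identified. As there is no edge of degree one, they are identified as in $\lst(1,2,3)$. Equation (\ref{eq:budget}) does not directly control the caps, so we count them using cohomology.

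\begin{lemma}\label{lem:caps}
The number of caps is bounded.
\end{lemma}

\begin{proof}
Associate a solid torus $U$ with each cap: this is $\lst_e$ if the cap lies in some $\lst_e$, and otherwise it is the cap itself. The interiors of these solid tori are disjoint. Let $Z$ be their complement. It has the homotopy type of a compact 3--manifold with one boundary torus for each cap, so the number of caps is at most $\dim H^1(Z;\Z_2)$.

Call a tetrahedron of type $\Tq$ in $Z$ a \emph{connector} if it is not a loop. A good edge $u$ of $Z$ lies in at most two connectors. This is clear if $\deg u=4$. If $\deg u=5$, then $u$ lies in the boundary of some $\lst_e$, where it has odd degree. Either this degree is at least three, or it is one and the loop containing $u$ lies outside $\lst_e$. Both cases leave at most two incidences.

Form the graph whose nodes are the even edges of $Z$ and whose arcs are the connectors. If all nodes of a component are good, then the tetrahedra and the tori $U$ incident with these nodes are closed under crossing faces, and so they fill $M$. In that case, treat the tetrahedra around one node as bad for the rest of this proof.

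Let $\xi$ be a cocycle on $Z$ that vanishes on all edges lying in bad tetrahedra. We show that $\xi=0$, which suffices by Lemma~\ref{lem:bad}. If $\xi$ vanishes on the edges of one face of a loop, then it vanishes on all edges of the loop. The same holds for the two boundary faces of a torus $U$. Now suppose that $\xi$ vanishes on one connector at a good edge $u$. Going around $u$ in both directions, we find that $\xi$ vanishes on all faces of $Z$ at $u$, and hence on the other connector, if there is one. Following the graph, we conclude that $\xi$ vanishes on every face of $Z$ that contains a good edge. Every other face lies in a bad tetrahedron.
\end{proof}

\subsection{Strings}\label{subsec:strings}

Call a good edge \emph{regular} if it has degree four and does not lie in a cap. Each good edge of degree three or five belongs to some $\lst_e$ of type $\Tq$, as $e$ or as $u(e)$. So, by Lemmas~\ref{lem:bad} and \ref{lem:caps}, all but boundedly many tetrahedra have only regular even edges.

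Let $u$ be regular, and let $\Delta$ be a loop containing it. Number the corners of $\Delta$ so that $u=01=23$ as oriented edges. Since $M$ is orientable and $\Delta$ is not a cap, the tetrahedra around $u$ are $\Delta,A,\Delta,A'$ in cyclic order, where $A$ is glued to the faces $012$ and $123$, and $A'$ to the faces $013$ and $023$. We have $A\ne A'$, since otherwise $c(M)=2$. Each of the two pairs of faces forms an annulus bounded by the odd edges $02$ and $13$, which we call the \emph{hinges} of $\Delta$. The tetrahedra $A$ and $A'$ are layered on these annuli along $u$.

It follows that all but boundedly many tetrahedra lie in a bounded number of disjoint \emph{strings}
$$\Delta_1,\ A_1,\ \Delta_2,\ \dots,\ A_{n-1},\ \Delta_n,$$
in which the $\Delta_j$ are loops at regular edges and consecutive tetrahedra are glued in the way just described. (A sequence that closes up fills $M$, and we cut it at one place.)

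The four odd edges of $A_j$ form two opposite pairs. One pair gives the hinges of $\Delta_j$, and the two edges of the other pair are identified by the gluing to $\Delta_j$. The same is true for $\Delta_{j+1}$. We say that the string \emph{turns} at $A_j$ if $\Delta_j$ and $\Delta_{j+1}$ use different pairs as hinges.

A substring with at least two loops and no turn is a \emph{chain}. It is obtained by repeatedly layering on an annulus. Before further identifications, it is a solid torus with four boundary faces, whose hinges are longitudes. Its interior embeds in $M$.

At a turn, both pairs of odd edges of $A_j$ are identified. The entire string is then a sequence of layerings on a two-triangle torus. The hinge between two consecutive turns is created just before the first of them and is flipped just after the second. So, between the second turn and the second last turn, every edge has all its incident tetrahedra in the string, and there are no further identifications. We call this part of the string a \emph{collar}. Its levels are parallel embedded tori.

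The levels contain odd edges, so they do not lie in balls. Since $M$ is hyperbolic, they bound solid tori. The \emph{solid torus of a collar} is the one that contains the collar and is bounded by one of its end levels. The boundaries of two such solid tori meet only in the vertex. The two solid tori cannot cover $M$, since then one would contain the exterior of the other and $\pi_1(M)$ would be cyclic. They are therefore nested or have disjoint interiors.

\subsection{Recognising the cores}

\begin{lemma}\label{lem:cores}
Let $Q$ be as in Theorem~\ref{thm:rank one}, and let $Q(\alpha^k)$ be closed fillings such that each slope $\alpha^k_i$ tends to infinity in the Farey graph. Let $X$ be a compact 3--manifold, bounded by tori, with fillings $X(\beta^k)\cong Q(\alpha^k)$ in which no core is null-homotopic. Then, after passing to a subsequence, there are an injection $i\mapsto j(i)$ and homeomorphisms $X(\beta^k)\to Q(\alpha^k)$ that take the core of $\beta^k_{j(i)}$ to the core of $\alpha^k_i$ for all $i$. Moreover, each $\beta^k_{j(i)}$ tends to infinity in the Farey graph.
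\end{lemma}

\begin{proof}
No core lies in a ball, so $X$ is irreducible. We use induction, first on the number of boundary tori of $X$ and then on its number of JSJ tori. If some $\beta^k_j$ is constant along a subsequence, we fill it and apply the induction hypothesis. So assume that the slopes $\beta_j^k$ are pairwise distinct for each $j$.

The manifold $X$ is not Seifert fibred, as it has hyperbolic fillings. Suppose it is hyperbolic. By Thurston's Dehn surgery theorem \cite{Thu}, there is $\varepsilon>0$ such that, for large $k$, the cores are exactly the primitive closed geodesics shorter than $\varepsilon$, in both $X(\beta^k)$ and $Q(\alpha^k)$. Mostow rigidity gives an isometry, which matches the cores. It induces a homeomorphism $X\to Q$ taking $\beta^k$ to $\alpha^k$. There are finitely many such homeomorphisms up to homotopy, and the lemma follows.

Suppose that $X$ has a JSJ torus. For large $k$, the filled JSJ pieces are hyperbolic or Seifert fibred. Since $X(\beta^k)$ is atoroidal, one of them has compressible boundary. So, along a subsequence, a fixed Seifert piece $Y$ becomes a fibred solid torus, with meridian $\gamma^k$ say. Its core is not null-homotopic, as it contains one of the original cores. Apply the induction hypothesis to the closure of $X\setminus Y$, with the slope $\gamma^k$ on the new boundary torus.

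If the core of $\gamma^k$ is not selected, we are done. If it is selected, then $\gamma^k$ tends to infinity in the Farey graph, so its intersection number with the fibre $f$ tends to infinity. This number is the multiplicity of the core as an exceptional fibre. For large $k$ the core is therefore not a fibre of $Y$, so it is the core of some $\beta_j^k$. We may assume that $j$ is constant. The product region between the two tori takes $(\gamma^k,f)$ to $(\beta_j^k,f)$, so $\beta_j^k$ also tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank one}]
Suppose that there are counterexamples $M_k=Q(\alpha^k)$ with all slopes tending to infinity in the Farey graph. They are hyperbolic for large $k$. Choose reduced minimal triangulations. Pass to a subsequence in which the number of strings is constant, and in which the number of turns of each string is constant or tends to infinity.

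Take the collar of each string whose number of turns tends to infinity. Cut all remaining parts of strings at their turns, which gives a number of chains and single tetrahedra that is bounded independently of $k$. The \emph{blocks} are the maximal solid tori of these collars, together with the chains that lie outside them. Their interiors are disjoint open solid tori. Each block contains an odd loop, so its core is not null-homotopic.

Replace each block by the cone on its boundary torus, which has two or four faces. The number of tetrahedra in the resulting complex is bounded independently of $k$. Along a subsequence this complex is constant, and we let $X$ be the exterior of its cone points. Then $M_k=X(\beta^k)$, and the blocks are the filling solid tori.

The meridian of a chain meets its hinge once, so it stays in a bounded part of the Farey graph. Hence all blocks selected by Lemma~\ref{lem:cores} are solid tori of collars. They display the filling, and their collars have more than $L$ tetrahedra for large $k$. This is a contradiction.
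\end{proof}

\section{Rank four}\label{sec:rank four}

In this section we prove Theorem~\ref{thm:rank four}. We bound the Euler characteristics in the fundamental equation in \S\ref{subsec:surfaces}, and the term $\Lambda$ in \S\ref{subsec:skew}.

\subsection{The homology of $N$}\label{subsec:homology}

All permutations of $1,\dots,5$ lift to homeomorphisms of $N$. Let $g_{ij}$ be the meridian of the edge $ij$ of the facet $1234$, reached by a straight path from a point of the triangle $123$. The orbifold double covered by $N$ has fundamental group generated by these six involutions, with one relation $(g_{ij}g_{ik}g_{il})^2=1$ for each edge $i5$. Taking the index $i\in\{1,2,3\}$ cyclically, put
$$x_i=g_{i4}\,g_{i,i+1},\qquad y_i=g_{i-1,i}\,g_{i4}.$$
The subgroup of words of even length is then
\begin{equation}\label{eq:presentation}
\pi_1(N)=\langle\, x_i,y_i\mid x_iy_i=y_ix_i,\quad y_1x_1y_2x_2y_3x_3=1,\quad x_1y_2x_3y_1x_2y_3=1\,\rangle.
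\end{equation}
Set
$$z_i=x_iy_i,\qquad b_i=x_iy_{i+1},\qquad c_i=y_ix_{i+1}.$$
The element $g_{ij}g_{ik}$ represents the slope $(jk|l5)$ on $T_i$. So the slopes of $\theta_i$ are $x_i,y_i,z_i$ for $i\le3$, and those of $\theta_4$ are $b_1,b_2,b_3$. The transposition $(4\,5)$ fixes $g_{i,i+1}$ and replaces $g_{i4}$ by $g_{i-1,i}\,g_{i4}\,g_{i,i+1}$. It therefore exchanges $x_i$ and $y_i$, and the slopes of $\theta_5$ are $c_1,c_2,c_3$.

Let $\widehat V=H_1(N;\Z_2)\cong\Z_2^5$. It is generated by the homology of $T_1,T_2,T_3$, and hence by that of any three boundary tori. The fifteen slopes above give the classes $x_i$, $y_j$ and $x_i+y_j$, which we call \emph{peripheral}. Let $\kappa=x_1+x_2+x_3=y_1+y_2+y_3$, and put
$$H=\{\psi\in H^1(N;\Z_2)\mid\psi(\kappa)=0\},\qquad V=\widehat V/\langle\kappa\rangle\cong\Z_2^4.$$
We call non-zero vectors \emph{points} and two-dimensional subspaces \emph{lines}. The peripheral classes map bijectively to the fifteen points of $V$. Thus the boundary tori give five lines $L_1,\dots,L_5$ that partition these points. Every non-zero $\psi\in H$ vanishes on seven points, and hence on exactly one $L_i$.

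The triangle $ijk$ lifts to a pair of pants $P_{ijk}\subset N$, whose slope on $T_i$ is $(jk|lm)$. Its dual class vanishes on two tori, so it is not in $H$. Since $H$ has index two, the class $\psi_{ij|kl}$ dual to $P_{ijk}+P_{ijl}$ is in $H$. It is zero on $T_m$. On the other four tori it is non-zero, and it vanishes on the slopes
\begin{equation}\label{eq:u}
u_i=(jm|kl),\quad u_j=(im|kl),\quad u_k=(ij|lm),\quad u_l=(ij|km).
\end{equation}
These fifteen classes are distinct, so they are all the non-zero elements of $H$.

\subsection{Surfaces dual to the fifteen classes}\label{subsec:surfaces}

The transposition $(i\,j)$ matches the slopes of $\theta_i$ with those of $\theta_j$, and in (\ref{eq:u}) it takes $u_i$ to $u_j$. The framing (\ref{eq:framing}) has the following two properties, which can be read off from the table.
\begin{enumerate}
\item[(F1)] Each matching is a transposition of $\{-1,0,\infty\}$. It fixes $-1$ if $\{i,j\}$ is $\{1,3\}$ or $\{2,4\}$, it fixes $\infty$ if $\{i,j\}$ is $\{1,2\}$ or $\{3,4\}$, and it fixes $0$ otherwise.
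\item[(F2)] The four slopes (\ref{eq:u}) are all $-1$ for $\psi_{13|24}$, and all $\infty$ for $\psi_{12|34}$.
\end{enumerate}
Consequently $u_i=u_j=-1$ happens only for $\psi_{13|24}$, and no class has $\{u_i,u_j\}=\{u_k,u_l\}=\{-1,0\}$.

\begin{proposition}\label{pro:surfaces}
Let $\psi=\psi_{ij|kl}$. Let $S\subset N$ be a properly embedded surface without sphere components, whose boundary consists of one curve on each $T_n$, $n\in\{i,j,k,l\}$, with slope $\gamma_n$ of the same parity as $u_n$. Then
$$-\chi(S)\ge\sum_n d(u_n,\gamma_n).$$
If $\psi\neq\psi_{13|24}$ and all $\gamma_n$ lie in $[2,3]$, then $-\chi(S)\ge2+\sum d(u_n,\gamma_n)$.
\end{proposition}

\begin{proof}
Discard the closed components. A non-zero class in $H^1(N;\Z_2)$ is non-zero on at least three boundary tori, so $S$ is now connected.

\emph{A graph manifold.} Let $F$ be obtained by filling $T_m$ along $(ij|kl)$; compare \cite{MPR}. In the 3--sphere, this deletes the vertex $m$ and doubles the edges $ij$ and $kl$. Neighbourhoods of the two resulting bigons lift to a decomposition $F=Y\cup_TY'$. Each piece is the product of a pair of pants and a circle. The fibre $f$ of $Y$ has slopes $u_i,u_j$, the fibre $f'$ of $Y'$ has slopes $u_k,u_l$, and the fibres meet once on the torus $T$.

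Let $t_i$ be a projective coordinate on the slopes of $T_i$ that takes $u_i$ to $\infty$ and the other two slopes of $\theta_i$ to $\pm\frac12$. Let $t_j$ be the coordinate on $T_j$ that corresponds to it under $(i\,j)$. If $\xi\in H^1(Y;\Z)$ has $\xi(f)\ne0$ and vanishes on the slopes $s_i$ and $s_j$, then
\begin{equation}\label{eq:ratio}
|\xi(f')|=|\xi(f)|\cdot|t_i(s_i)-t_j(s_j)|.
\end{equation}
By symmetry it suffices to check this for $\psi_{12|45}$. Here we fill along $z_3$. The basis $x_1,y_2,z_1$ of $H_1(Y;\Z)$ remains independent in $H_1(F;\Z)$, and $f=z_1=-z_2$ and $f'=b_1=x_1+y_2$. The slopes $x_1=(24|35)$ and $y_2=(14|35)$ are matched. So we can take $t_1(s_1)=\xi(x_1)/\xi(z_1)-\frac12$ and $t_2(s_2)=\xi(y_2)/\xi(z_2)-\frac12$, and (\ref{eq:ratio}) follows. This calculation also shows that a surface in $F$ whose boundary has the given parities meets $f$ and $f'$ an even number of times.

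\emph{Simplifying the surface.} Compress $S$ in $F$ whenever possible, discarding closed components, and otherwise $\partial$--compress it. We end with an incompressible and $\partial$--incompressible surface $S'$. A $\partial$--compression of an incompressible surface runs across the annulus complementary to its boundary curve. It therefore replaces this curve by a single curve whose slope is adjacent in the parity tree. So $S'$ has one boundary curve on each $T_n$, of slope $s_n$ say.

Isotope $S'$ to meet $T$ in as few curves as possible. They are essential, and their number is even. Thus a $\partial$--compression of $S'\cap Y$ towards $T$ would join distinct curves and reduce their number. So $S'\cap Y$ is incompressible and $\partial$--incompressible, and hence vertical or horizontal \cite{Wal,Fro}. (This does not require two-sidedness. Cut $Y$ along two vertical annuli that meet the surface minimally. In the resulting solid torus, any component other than a vertical annulus or a meridian disc would give a $\partial$--compression along a fibre segment in $\partial Y$.) The same holds in $Y'$.

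Let $q=\iota(u_i,s_i)=\iota(u_j,s_j)$ and $q'=\iota(u_k,s_k)=\iota(u_l,s_l)$. Then $-\chi(S'\cap Y)=q$ and $-\chi(S'\cap Y')=q'$. Using (\ref{eq:half}), we obtain
$$-\chi(S)\ \ge\ q+q'+\sum d(s_n,\gamma_n)\ \ge\ \sum\big(d(u_n,s_n)+d(s_n,\gamma_n)\big)\ \ge\ \sum d(u_n,\gamma_n).$$
This is the first claim. If a compression was used, then the two ends differ by at least two. If not, then all four expressions are congruent modulo two. So the second claim can fail only if $S'$ is connected, each $s_n$ lies on the geodesic from $u_n$ to $\gamma_n$, and $\iota(u_n,s_n)=2d(u_n,s_n)$ for each $n$. Assume this, together with the hypotheses of the second claim.

\emph{The equality case.} Suppose $q>0$, and let $n\in\{i,j\}$. There are three possibilities.
\begin{itemize}
\item $u_n=-1$. The geodesic to $\gamma_n$ begins $-1,1,3$. Any next vertex lies in $(2,3)$ and meets $u_n$ more than six times. So either $s_n=1$, $q=2$ and $t_n(s_n)=0$, or $s_n=3$, $q=4$ and $|t_n(s_n)|=\frac14$.
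\item $u_n=0$. The geodesic begins $0,2$. Any next vertex lies in $(2,3)$ and meets $u_n$ more than four times. So $s_n=2$, $q=2$ and $|t_n(s_n)|=1$.
\item $u_n=\infty$. Then $s_n\in(2,3)$ and $|t_n(s_n)|=s_n+\frac12>\frac52$.
\end{itemize}
In the last two cases, $t_n(s_n)$ and $t_n(-1)$ have opposite signs. If $u_i=u_j$, then this slope is $0$ or $\infty$, since $\psi\ne\psi_{13|24}$. By (F1) the matching then moves $-1$, so $t_i(s_i)$ and $t_j(s_j)$ have opposite signs. If $u_i\neq u_j$, we compare absolute values. In all cases $|t_i(s_i)-t_j(s_j)|\ge1$, with equality only if $\{u_i,u_j\}=\{-1,0\}$. Apply (\ref{eq:ratio}) to the class dual to the horizontal surface $S'\cap Y$. This gives $q'\ge q$, with equality only if $\{u_i,u_j\}=\{-1,0\}$.

The same argument applies with $Y$ and $Y'$ exchanged. Since $S'$ is connected and $f\ne f'$, one of $q,q'$ is positive. Hence both are positive and they are equal. Then $\{u_i,u_j\}=\{u_k,u_l\}=\{-1,0\}$, which we have excluded.
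\end{proof}

\subsection{Ten skew tetrahedra do not suffice}\label{subsec:skew}

Consider a triangulation as in Theorem~\ref{thm:rank four}. The edges of $\partial W_i$ have the three points of $L_i$ as colours, so the $W_i$ meet only in the vertex and \S\ref{subsec:colouring} applies with $h=5$. After flips in $C$, the triangulation is reduced.

\begin{proposition}\label{pro:skew}
The complex $C$ has at least eleven skew tetrahedra. In particular, $\Lambda\ge11$.
\end{proposition}

\begin{proof}
The second statement follows from the first by Lemma~\ref{lem:surplus}.

\emph{Signs.} Fix a cyclic order on the three points of each line of $V$. An oriented face of rank two spans a line and orders its points cyclically, so it has a sign. Give the faces of each tetrahedron of $C$ the boundary orientation. Faces that are glued together have opposite signs, and the two faces of $\partial W_i$ have the same sign. A tetrahedron of rank two without null edges has four faces with the same line and the same sign. A tetrahedron of rank two with a null edge has two faces of rank two, with the same line and opposite signs.

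Therefore the signed number of faces with line $L_i$ in tetrahedra of rank three is $2$ modulo $4$. The four lines of such a tetrahedron are distinct and meet pairwise, so at most one of them is among the $L_i$. Thus there are at least ten tetrahedra of rank three.

Suppose there are only ten skew tetrahedra. Each then has one face, its \emph{base}, whose line is some $L_i$, and each $L_i$ occurs twice. The other faces are \emph{sides}, and the edges not in the base are \emph{apex edges}. Since no tetrahedron of rank two has a null edge, the tetrahedra of rank at most one are closed under crossing faces in $M$. So there are none, and $C$ has no null edges.

\emph{Lifts.} A line of $V$ has four \emph{lifts} to lines of $\widehat V$, and the homology classes of the edges of a face determine one of them. The four faces of a tetrahedron of rank two give either the same lift four times, or each lift once. For a lift $\lambda$, let $\nu(\lambda)$ be the signed number of faces of skew tetrahedra with lift $\lambda$, minus the signed number of such faces in $\bigcup\partial W_i$. Then:
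\begin{equation}\label{eq:star}
\text{the four lifts of any line have the same value of $\nu$ modulo $4$.}
\end{equation}
At least one lift of $L_i$ occurs neither in a base nor in $\partial W_i$. So (\ref{eq:star}) shows that both bases with line $L_i$ have the same lift as $\partial W_i$, and that they have equal signs. In particular, all base edges have peripheral classes.

Every line other than the $L_i$ meets three of the $L_i$. Call it \emph{special} if the peripheral classes over its three points add up to zero, and \emph{ordinary} otherwise. A lift of a special line has zero or two non-peripheral points. A lift of an ordinary line has one or three. Every side has a peripheral edge, so by (\ref{eq:star}) we have $\nu\equiv0\pmod4$ on all lifts of ordinary lines.

Any three boundary tori generate $\widehat V$, so they satisfy just one relation, which comes from $P_{ijk}$. Hence a point of $L_i$ lies on exactly two special lines, and these meet complementary pairs of the other four $L_j$. Two sides of a tetrahedron share an apex colour and both meet the line of the base, so they are not both special. A side is ordinary exactly when just one of its two apex edges is peripheral, so the number of ordinary sides is even. Each skew tetrahedron therefore has exactly one special side, and is of one of two kinds:
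\begin{itemize}
\item[(A)] the two apex edges of the special side are peripheral, and the third is not;
\item[(B)] the two apex edges of the special side are not peripheral, and the third is.
\end{itemize}

\emph{Octahedra.} Let $v$ be a point of $L_i$. The six other lines through $v$ correspond bijectively to the pairs $\{L_j,L_k\}$ that they meet. Join two of them if their pairs overlap. This gives the graph $O_v$ of an octahedron. Its poles are the two special lines, and its equator consists of the four ordinary lines.

An apex edge of colour $v$ gives an \emph{arc} in $O_v$, joining the lines of the two sides that contain it. The position of this arc determines the line of the base and the three apex colours. Give an arc weight two if it lies in the equator, and weight one otherwise. Call it peripheral if its edge is. For both kinds (A) and (B), the peripheral arcs of a tetrahedron have total weight two. So all peripheral arcs together have weight $20$.

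Each of the two tetrahedra with base $L_i$ has one side containing its base edge of colour $v$. Let $\ell_v,\ell'_v\in O_v$ be the lines of these sides. In two of the four lifts of a line through $v$, the point over $v$ is peripheral. So (\ref{eq:star}) implies that, modulo two,
\begin{equation}\label{eq:cycles}
\begin{gathered}
\text{the peripheral arcs in $O_v$ form a chain with boundary $\ell_v+\ell_v'$,}\\
\text{and the other arcs in $O_v$ form a cycle.}
\end{gathered}
\end{equation}

\emph{Counting weights.} Let $w_i$ be the total weight of the peripheral arcs with colours in $L_i$. The apex colours of a tetrahedron with base $L_i$ are three of the four points of a coset of $L_i$, and this coset meets each other $L_j$ once. We compare the two tetrahedra with base $L_i$.
\begin{enumerate}
\item[(a)] They use different cosets. Then $\ell_v\ne\ell_v'$ for all three $v$, and for at least one $v$ both lines are ordinary. By (\ref{eq:cycles}), $w_i\ge1+1+2$.
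\item[(b)] They use different triples in the same coset. Then $\ell_v$ and $\ell_v'$ are antipodal in $O_v$ for two values of $v$. So there are at least four peripheral arcs.
\item[(c)] They use the same triple. Then $\ell_v=\ell_v'$ for all $v$. The two sides have the same sign, because the bases do. Suppose $\nu$ is even on the lifts of $\ell_v$. Then the sum of $\nu$ over the two lifts that are peripheral at $v$ is divisible by four, while these two sides contribute $\pm2$. So there is a peripheral arc in $O_v$, and by (\ref{eq:cycles}) there are at least two. This applies to the two ordinary lines $\ell_v$, so again there are at least four peripheral arcs.
\end{enumerate}
Since $\sum w_i=20$, we have $w_i=4$ for all $i$. It follows in each case that at most one peripheral equatorial arc has its colour in $L_i$.

Suppose that $\nu$ is odd on the lifts of a special line, and that this line meets $L_i,L_j,L_k$. Then it is the line of a side of three tetrahedra of kind (B). Their third apex edges give three peripheral equatorial arcs with colours in $L_l\cup L_m$, which is impossible. So $\nu$ is even on every lift. Case (c) would now give $w_i\ge6$, so it does not occur. Hence no two arcs occupy the same position. Moreover, the tetrahedra of kind (B) come in pairs, with the same base line and the same special line.

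\emph{The contradiction.} Consider the non-peripheral arcs. A tetrahedron of kind (A) has one, and it is equatorial. A pair of kind (B) has apex colours $\{y,z,p\}$ and $\{y,z,p'\}$, where $\langle y,z\rangle$ is the special line. Its two non-peripheral arcs in $O_y$ form a path from $\langle y,p\rangle$ through a pole to $\langle y,p'\rangle$. Replace this path by the equatorial arc with the same ends, and do the same in $O_z$. The new arcs are in the positions belonging to the triples $\{y,p,p'\}$ and $\{z,p,p'\}$ over the same base line. These positions were unoccupied.

We now have ten equatorial arcs in distinct positions. By (\ref{eq:cycles}), they form a cycle modulo two in each $O_v$. They are therefore a union of whole equators. But an equator has four arcs, and ten is not divisible by four.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank four}]
Let $\delta=\sum d(\theta_i,\theta'_i)$. Lemma~\ref{lem:fundamental} and Proposition~\ref{pro:skew} give
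$$\sum_{\psi\in H}-\chi(S_\psi)=4m+12-2\Lambda\le4m-10.$$
Each non-zero class in $H^1(T_i;\Z_2)$ is the restriction of four elements of $H$. By Proposition~\ref{pro:surfaces} and (\ref{eq:three trees}), the left side is at least $4\delta$. As $m$ is an integer, $m\ge\delta+3$. If all slopes lie in $[2,3]$, then fourteen of the classes contribute two more each. So $4m\ge4\delta+38$, and $m\ge\delta+10$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section we construct the minimal triangulations and prove Theorem~\ref{thm:main}. Let $M=N(\alpha_1,\dots,\alpha_5)$ be as in that theorem, and let $\varphi\in H^1(M;\Z_2)$ be non-zero on all five cores. As the number of partial quotients of a slope tends to infinity, so does its distance from $\infty$ in the Farey graph. In particular, $M$ is hyperbolic when $R$ is large.

The shortest path in the Farey tree from $\theta_i$ to a triangle containing $\alpha_i$ has length $\cf(\alpha_i)$. Since $2<\alpha_i<3$, it begins
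\begin{equation}\label{eq:path}
(-1,0,\infty),\quad(0,1,\infty),\quad(1,2,\infty),\quad(2,3,\infty),\quad(2,\tfrac52,3).
\end{equation}

\subsection{The triangulations}

The construction fills a fixed central piece with layered solid tori, in the manner of the bricks of Martelli and Petronio~\cite{MP}.

\begin{proposition}\label{pro:upper}
If $M$ is hyperbolic, then $c(M)\le5+\sum\cf(\alpha_i)$.
\end{proposition}

\begin{proof}
A word $w_1\cdots w_6$ labels an octahedron with vertices $v_0,\dots,v_5$, where $v_j$ is opposite $v_{j+3}$: the oriented edge $v_{j-1}v_j$ has label $w_j$, and $v_{j-1}v_{j+1}$ has label $w_jw_{j+1}$. Take the three octahedra
$$O_1:\ y_1x_1y_2x_2y_3x_3,\qquad O_2:\ x_1y_1x_2y_2x_3y_3,\qquad O_3:\ x_1y_2x_3y_1x_2y_3.$$
Their edge labels are the fifteen elements $x_i,y_i,z_i,b_i,c_i$ of \S\ref{subsec:homology}. Respecting labels, glue
\begin{itemize}
\item $O_1$ to $O_2$ along the face $(z_1,z_2,z_3)$;
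\item $O_1$ to $O_3$ along the three faces $(x_i,y_{i+1},b_i)$;
\item $O_2$ to $O_3$ along the three faces $(y_i,x_{i+1},c_i)$.
\end{itemize}
This identifies all edges with the same label. Ten faces remain free, two for each of the triples $\theta_1,\dots,\theta_5$. To the $i$--th pair attach the layered solid torus with meridian $\alpha_i$.

The result has one vertex, and its Euler characteristic is $1-15+17-3=0$. It is therefore a closed 3--manifold. The faces of the octahedra give the presentation (\ref{eq:presentation}), and the solid tori kill the $\alpha_i$. So its fundamental group is $\pi_1(M)$, and it is homeomorphic to $M$ by geometrisation and Mostow rigidity.

Divide each octahedron into four tetrahedra around the axis $v_0v_3$. This gives $12+\sum(\cf(\alpha_i)-1)$ tetrahedra in total. The edge $z_2$ lies in one tetrahedron of $O_1$ and one of $O_2$. The edge $b_3$ lies in another tetrahedron of $O_1$ and one of $O_3$. These edges have slope $-1$ on $T_2$ and $T_4$ respectively, so by (\ref{eq:path}) each has degree one in its layered solid torus. Thus both have degree three, and the six incident tetrahedra are distinct. Two 3--2 moves complete the construction.
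\end{proof}

\subsection{The norm of $\varphi$}

To apply Theorem~\ref{thm:rank one}, we need $\|\varphi\|$ only up to an additive constant. For a slope $p/q$ on $T_i$, put $|p/q|=\max\{|p|,|q|,|p+q|\}$. The next lemma is an instance of the combinatorial area estimates of Casson and Lackenby \cite{Lac}; see also \cite{FG}.

\begin{lemma}\label{lem:length}
Let $G\subset N$ be an incompressible and $\partial$--incompressible surface without sphere or disc components. Then $-\chi(G)\ge\frac13\sum|\gamma|$, where $\gamma$ runs over the curves of $\partial G$.
\end{lemma}

\begin{proof}
The manifold $N$ consists of ten truncated tetrahedra, with six around each interior edge. Each $T_i$ is triangulated like $\theta_i$ scaled by one half, so an edge path homotopic to $\gamma$ has at least $2|\gamma|$ edges.

Put $G$ in normal form. In particular, no arc of $G$ in a face joins an edge to itself, or joins an interior edge to an adjacent boundary edge. Give the normal discs angles $\pi/3$ at interior edges and $\pi/2$ at boundary edges. A disc with $j$ corners on interior edges and $k$ arcs on $\partial N$ has area $\frac{2\pi}{3}j+\pi k-2\pi$, and the areas add up to $-2\pi\chi(G)$. If $k=0$ then $j\ge3$, and if $k=1$ then $j\ge2$. So the area is at least $\pi k/3$, unless $(j,k)=(0,2)$. Such a disc has area zero and runs parallel to an interior edge.

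Consecutive arcs of $\gamma$ that belong to discs of this last kind turn around the same vertex of $T_i$. Hence $\gamma$ is homotopic to an edge path with at most one edge for each of its other arcs. There are thus at least $2|\gamma|$ other arcs, and $-2\pi\chi(G)\ge\frac{2\pi}3\sum|\gamma|$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $\omega_i\in\{2,3,\infty\}$ have the parity of $\alpha_i$. Then $\|\varphi\|\ge\sum d(\omega_i,\alpha_i)-5$.
\end{lemma}

\begin{proof}
Let $S$ be an incompressible surface without sphere components that is dual to $\varphi$ and has $-\chi(S)=\|\varphi\|$. Isotope it so that $G=S\cap N$ has no disc components, $\chi(G)$ is as large as possible and, subject to this, $G$ has as few boundary curves as possible. A compression or $\partial$--compression disc for $G$ would guide an isotopy of $S$ improving this choice. So Lemma~\ref{lem:length} applies to $G$.

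The class $\varphi$ is non-zero on $T_i$ and vanishes on $\alpha_i$. Hence $S\cap T_i$ consists of an odd number $n_i$ of parallel curves, whose slope $s_i$ has the parity of $\alpha_i$. Let $S_i$ be the part of $S$ in the $i$--th filling solid torus. If $s_i\ne\alpha_i$, join all but one of the curves in pairs by annuli. Proposition~\ref{pro:BW} then gives $-\chi(S_i)\ge d(s_i,\alpha_i)-1$. If $s_i=\alpha_i$, then $-\chi(S_i)\ge-n_i$ and $|s_i|\ge3$. Adding up, we find that
$$\|\varphi\|\ge\sum_i\big(\tfrac13|s_i|+d(s_i,\alpha_i)-1\big).$$
If $s_i\notin(2,3)$, then the geodesic from $s_i$ to $\alpha_i$ passes through $\omega_i$. If $s_i\in(2,3)$, then each flip on the way from $(2,3,\infty)$ to $s_i$ raises the largest value of $|\cdot|$ by at least three, so $d(\omega_i,s_i)\le\frac13|s_i|$. In both cases $\frac13|s_i|+d(s_i,\alpha_i)\ge d(\omega_i,\alpha_i)$.
\end{proof}

\subsection{Minimality}

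\begin{lemma}\label{lem:solid torus}
Let $W$ be a solid torus with meridian $\alpha$, triangulated with $n$ tetrahedra and with two-triangle boundary $\theta'$. Let $u$ be the slope of $\theta'$ with the parity of $\alpha$. Then $n\ge2d(u,\alpha)-2$. If flipping $u$ in $\theta'$ increases its distance from $\alpha$, then $n\ge2d(u,\alpha)-1$.
\end{lemma}

\begin{proof}
We may assume that $u\ne\alpha$. Let $\alpha'$ be a neighbour of $u$ with $d(\alpha',\alpha)=d(u,\alpha)+1$. By Proposition~\ref{pro:BW} and (\ref{eq:JRST}), the lens space with meridians $\alpha$ and $\alpha'$ has complexity at least $2d(u,\alpha)-1$. Under the additional hypothesis, folding $\partial W$ along $u$ gives such a lens space. In general, $\lst(1,2,3)$ can be glued to $W$ with its edge $2$ on $u$ and its edge $1$ on either of the other two edges. The two resulting meridians are distinct neighbours of $u$, so one of them can serve as $\alpha'$.
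\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\ell_i=\cf(\alpha_i)$, and let $\theta_i=\theta_i^0,\theta_i^1,\dots,\theta_i^{\ell_i}$ be the path (\ref{eq:path}) to $\alpha_i$. Let $u_i^j$ be the slope of $\theta_i^j$ with the parity of $\alpha_i$, and put $J=B+4$. The partial quotients $2b_1,\dots,2b_r$ are even. So, from $\theta_i^J$ onwards, exactly every second flip changes the slope of this parity, and the last flip is one of these. Hence, for $j\ge J$,
\begin{equation}\label{eq:balanced}
\ell_i-j=\begin{cases}2d(u_i^j,\alpha_i)-1&\text{if the next step flips $u_i^j$,}\\ 2d(u_i^j,\alpha_i)&\text{otherwise.}\end{cases}
\end{equation}
In particular $\ell_i\le J+2d(\omega_i,\alpha_i)$. Proposition~\ref{pro:upper} and Lemma~\ref{lem:norm} now give
$$c(M)\le 5J+15+2\|\varphi\|.$$

Apply Theorem~\ref{thm:rank one} with $D=5J+15$ and $L=2J+16$. For $R$ large enough in terms of $B$, we obtain a minimal triangulation that displays the filling. There are no edges of degree two, so the outer $L$ layers of $W_i$ trace a geodesic in the Farey tree. After replacing $W_i$ by the smaller solid torus if necessary, we may assume that its boundary $\theta_i'$ satisfies
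$$d_i:=d(\theta_i,\theta'_i)\ge J+8.$$
Let $n_i$ be the number of tetrahedra in $W_i$, and let $u_i'$ be the slope of $\theta_i'$ with the parity of $\alpha_i$. Let $\theta_i^j$ be the point of the path nearest to $\theta'_i$. Then $d(u_i',\alpha_i)\ge d(u_i^j,\alpha_i)$. There are three cases.
\begin{enumerate}
\item If $j\ge J$ and $\theta_i'=\theta_i^j$, then Lemma~\ref{lem:solid torus} and (\ref{eq:balanced}) give $n_i\ge\ell_i-j-1$. So $d_i+n_i\ge\ell_i-1$.
\item If $j\ge J$ and $\theta_i'\ne\theta_i^j$, then $n_i\ge\ell_i-j-2$ and $d_i\ge j+1$. Again $d_i+n_i\ge\ell_i-1$.
\item If $j<J$, then $n_i\ge2d(u_i^J,\alpha_i)-2\ge\ell_i-J-2$. So $d_i+n_i\ge(\ell_i-1)+7$.
\end{enumerate}
If the third case does not occur, then all slopes of all $\theta'_i$ lie in $[2,3]$, and we use the second bound of Theorem~\ref{thm:rank four}. If it occurs for some $i$, we use the first bound. Either way,
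$$c(M)=m+\sum n_i\ \ge\ 10+\sum(\ell_i-1)=5+\sum\cf(\alpha_i).$$
This matches Proposition~\ref{pro:upper}.
\end{proof}

\subsection{Explicit families}\label{subsec:families}

The class dual to $P_{123}+P_{135}+P_{145}$ is non-zero on all five boundary tori. By (\ref{eq:framing}), it vanishes on the slopes $-1,-1,0,0,-1$ of $T_1,\dots,T_5$. So it extends over every filling whose slopes have these parities, and the extension is non-zero on all five cores.

The parity of a slope in Theorem~\ref{thm:main} is that of $[2,a_1,\dots,a_s,1]$. Thus $\lambda_k$ has the parity of $[2,1]=3$, which is that of $-1$. Likewise $\mu_k$ has the parity of $[2,1,1,1]=8/3$, which is that of $0$. Theorem~\ref{thm:main} gives the complexity $5+5(2k+1)$, and Corollary~\ref{cor:family} follows.

\textbf{Exponentially many manifolds of each large complexity.}
Fix $\alpha_2,\dots,\alpha_5$ as in Corollary~\ref{cor:family}, with $k$ large. Let $\alpha_1$ be either
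$$[2,2b_1,\dots,2b_r,1]\qquad\text{or}\qquad[2,1,1,1,2b_1,\dots,2b_r,1],\qquad r\ge R.$$
Both slopes have the parity of $-1$, and $\cf(\alpha_1)$ is odd for the first and even for the second. Let $(b_1,\dots,b_r)$ run over the compositions of a large integer into at least $R$ parts. For some $\varepsilon>0$ and every large $n$, this gives at least $\varepsilon\,2^{n/2}$ fillings of complexity exactly $n$. When $R$ is large, the cores are the five shortest geodesics, so any two of these fillings that are homeomorphic are related by one of the finitely many isometries of $N$. After decreasing $\varepsilon$, the same count therefore holds for pairwise distinct closed hyperbolic 3--manifolds.

\end{document}
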